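\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\rE}{\operatorname{E}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\lspan}{\operatorname{span}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\vphi}{\varphi}

\begin{document}

\begin{center}
{\LARGE\bf An inner amenable and a non inner amenable\vspace{0.5ex}\\ group with the same von Neumann algebra}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We construct finitely presented icc groups $G$ and $H$ with $\rL G \cong \rL H$ such that $G$ is inner amenable and $H$ is not. For every $n$, we also construct an inner amenable icc group of type $\rF_n$ whose II$_1$ factor does not have property Gamma. On the other hand, inner amenability is equivalent to property Gamma for all icc groups without infinite locally finite subgroups. So Effros' question has a positive answer for torsion-free groups.
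\end{abstract}

\section{Introduction}

The first invariant that could tell two II$_1$ factors apart was \emph{property Gamma} of Murray and von Neumann \cite{MvN43}. For a II$_1$ factor $(M,\tau)$ with separable predual, it asks for unitaries $x_n \in M$ of trace zero such that $\|x_n y - y x_n\|_2 \to 0$ for every $y \in M$.

A countable group $G$ is \emph{inner amenable} if $G \setminus \{e\}$ carries a conjugation invariant mean, i.e.\ a conjugation invariant, finitely additive probability measure on all its subsets. For groups with infinite conjugacy classes (icc), Effros \cite{effros} showed that property Gamma of the group von Neumann algebra $\rL G$ forces $G$ to be inner amenable, and he asked about the converse. Vaes \cite{vaes} found a counterexample, which is not finitely generated. Recently Li \cite{li} found a finitely generated one, using modules over $\F_2[t]$ that are connected by a shift. As shown in \cite{li}, that group is not finitely presented, and the stronger finiteness questions of \cite[Question 6.3]{BZ} were left open.

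These examples do not exclude that inner amenability of $G$ is detected by some other property of $\rL G$. Inner amenability is an invariant of the reduced C$^*$-algebra with its trace, but it is not an invariant of measure equivalence \cite{DTW}. Whether it is an invariant of $\rL G$ is recorded as unknown in \cite{HKE}.

We prove that no property of $\rL G$ can characterize inner amenability, even for finitely presented groups. Theorem \ref{thm.main} provides finitely presented icc groups $G$ and $H$, of which only $G$ is inner amenable, that have the same II$_1$ factor and even a common Cayley graph. By Effros' theorem applied to $H$, this factor does not have property Gamma. Theorem \ref{thm.Fn} provides, for every $n$, a counterexample to Effros' question of type $\rF_n$, i.e.\ admitting a classifying space with finite $n$-skeleton. Finally, Theorem \ref{thm.torsion} says that every counterexample contains an infinite locally finite subgroup. So the answer to Effros' question is positive for torsion-free groups, and there is no counterexample with a finite classifying space. We do not decide whether there is one of type $\rF_\infty$.

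Theorem \ref{thm.main} has a counterpart in ergodic theory: by Hjorth and Kechris \cite[Theorem A3.2]{HK}, spectral gap can be lost when passing to an orbit equivalent action. In our case, the stable letter of an HNN extension is multiplied by a unitary that is an infinite sum of pieces of group elements. As in \cite{vaes,li}, the invariant mean is a limit of measures on finite abelian subgroups. The finiteness properties are obtained by adapting Brown's treatment of the Houghton groups \cite{brown}. The proof of Theorem \ref{thm.torsion} is an elementary randomization argument. The closest earlier result is due to Bannon, Marrakchi and Ozawa \cite[Theorem A]{BMO}. It implies that a II$_1$ factor has property Gamma if it has a co-amenable subalgebra with diffuse relative commutant.

\section{Construction of the groups $G_0$, $G$ and $H$}

Fix an integer $r \geq 3$ and put $\N = \{0,1,2,\ldots\}$. All vector spaces in the construction are over $k = \Z/2\Z$. Let $E$ be the vector space with basis $e_{j,n}$, where $1 \leq j \leq r$ and $n \in \N$. We call $n$ the \emph{level} of $e_{j,n}$. For $p \in \N^r$, put $E_p = \lspan\{e_{j,n} \mid n < p_j\}$. Define
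$$K := E \oplus E \oplus E \oplus E$$
and write $e^i_{j,n}$ for the vector $e_{j,n}$ in the $i$-th summand.

Let $\Gamma$ be the group of all linear automorphisms $\gamma$ of $K$ for which there is a vector $\si(\gamma) \in \Z^r$ with
$$\gamma(e^i_{j,n}) = e^i_{j,n+\si(\gamma)_j} \quad\text{for all $i,j$ and all large enough $n$.}$$
When all coordinates of $p$ are large, $\gamma$ maps $E_p^4$ onto $E_{p+\si(\gamma)}^4$. In particular, $\sum_j \si(\gamma)_j = 0$. Put $A := K \rtimes \Gamma$.

Define $T : E \to E$ by $T e_{j,0} = 0$ and $T e_{j,n} = e_{j,n-1}$ for $n \geq 1$. We let $T$ act diagonally on $E^2$ and on $K$. For $2 \leq j \leq r$, let $s_j$ be the automorphism of $E$ given by
$$\cdots \mapsto e_{j,1} \mapsto e_{j,0} \mapsto e_{1,1} \mapsto e_{1,2} \mapsto \cdots$$
and fixing all other basis vectors, including $e_{1,0}$. Write elements of $K$ as $x = (x_1,x_2,x_3,x_4)$, or as $x = (d_1,d_2)$ with $d_1 = (x_1,x_2)$ and $d_2 = (x_3,x_4)$. Let $F$ be the free group with generators $a_1,\ldots,a_r,b_1,b_2,b_3$, acting on $K$ by
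\begin{align*}
& a_1 x = (x_1,\, x_2+x_1,\, x_3,\, x_4+x_3) \; , \qquad a_j x = (s_j x_1,\, x_2,\, s_j x_3,\, x_4) \quad (2 \leq j \leq r) \; , \\
& b_1 x = (d_1 + T d_2,\, d_2) \; , \qquad b_2 x = (d_1,\, d_2 + T d_1) \; , \qquad b_3 x = (d_1+d_2,\, d_2) \; .
\end{align*}
For fixed $j$ and large $n$, each of these operators, as well as its inverse, acts on the vectors $e^i_{j,n}$ by a $4 \times 4$ matrix of Laurent polynomials in the shift $n \mapsto n-1$. Such matrices commute with that shift, so the operators normalize $\Gamma$. Hence $F$ acts on $A$, and we define
$$G_0 := A \rtimes F \qquad\text{and}\qquad \Lambda := K \rtimes \langle a_1,\ldots,a_r \rangle < G_0 \; .$$
The group $\Lambda$ is finitely generated. Indeed, $s_2,\ldots,s_r$ act transitively on the basis vectors other than $e_{1,0}$, and $a_1 - 1$ maps the first and third summands of $K$ onto the second and fourth. So $\Lambda$ is generated by the $a_j$ and $e^1_{1,0}, e^1_{1,1}, e^3_{1,0}, e^3_{1,1}$.

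For $x \in K$, let $\chi(x) \in k$ be the coefficient of $e^1_{1,0}$. This functional is invariant under all $a_j$, so it extends to a homomorphism $\chi : \Lambda \to k$ with $\chi(a_j) = 0$. Put $G_1 = G_0 \times \langle z \rangle$, where $z$ has order $2$, and define the embedding $\theta : \Lambda \to G_1$ by $\theta(l) = l z^{\chi(l)}$. Our two groups are the HNN extensions
\begin{align*}
G &:= \langle G_1, t \mid t l t^{-1} = l \;\text{ for all } l \in \Lambda \rangle \; , \\
H &:= \langle G_1, t \mid t l t^{-1} = \theta(l) \;\text{ for all } l \in \Lambda \rangle \; .
\end{align*}

\begin{theorem}\label{thm.main}
The groups $G$ and $H$ are finitely presented and icc, and $\rL G \cong \rL H$. The group $G$ is inner amenable, while $H$ is not. In particular, $\rL G$ does not have property Gamma. Moreover, $G$ and $H$ admit finite generating sets with isomorphic Cayley graphs.
\end{theorem}

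\begin{theorem}\label{thm.Fn}
The group $G_0$ is icc, inner amenable and of type $\rF_{r-1}$, and $\rL G_0$ does not have property Gamma.
\end{theorem}

The next result shows that the torsion in these examples cannot be avoided.

\begin{theorem}\label{thm.torsion}
Let $Q$ be a countably infinite icc group that has no infinite locally finite subgroup, for instance a virtually torsion-free icc group. Then $Q$ is inner amenable if and only if $\rL Q$ has property Gamma.
\end{theorem}

\section{Proof of Theorems \ref{thm.main} and \ref{thm.Fn}}

We write $u_g$ for the canonical unitaries of a group von Neumann algebra, $\tau$ for its trace and $\rE_P$ for the trace preserving conditional expectation onto a subalgebra $P$. An \emph{invariant mean} on a group always means a conjugation invariant one.

The first lemma is essentially contained in \cite[Section 5]{brown}. We include the short proof.

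\begin{lemma}\label{lem.flag}
Let $s \geq 1$ and let $\Sigma$ be a flag complex whose vertices are colored by $1,\ldots,s$, adjacent vertices having different colors. Assume that for every color $j$, any set of at most $2s-2$ vertices of colors different from $j$ has a common neighbor of color $j$. Then $\Sigma$ is $(s-2)$-connected.
\end{lemma}
\begin{proof}
For $s=1$, the assumption says that $\Sigma$ is nonempty. Let $s \geq 2$ and fix a vertex $v$ of color $1$. For $0 \leq j \leq s$, let $\Sigma_j$ be the full subcomplex spanned by $v$, its neighbors and all vertices of color at most $j$. Then $\Sigma_0$ is a cone and $\Sigma_s = \Sigma$. We get $\Sigma_j$ from $\Sigma_{j-1}$ by coning off the links of pairwise nonadjacent vertices $w$ of color $j$.

The link of such a $w$ in $\Sigma_{j-1}$ is a flag complex with $s-1$ colors, and it satisfies the assumption of the lemma. Indeed, take a color $i \neq j$ and at most $2s-4$ vertices of the link with colors different from $i$. Add $w$ to this set, and also add $v$ if $i \neq 1$. A common neighbor of color $i$ then lies in the link. By induction, all these links are $(s-3)$-connected. So every $\Sigma_j$ is $(s-2)$-connected.
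\end{proof}

\begin{lemma}\label{lem.finiteness}
The group $G_0$ is of type $\rF_{r-1}$. In particular, it is finitely presented.
\end{lemma}
\begin{proof}
Since $F$ is free of finite rank, it suffices to treat $A$. Relabel the basis of $K$ as $\eps_{j,4n+i-1} := e^i_{j,n}$. For $p \in \N^r$, put $K_p = \lspan\{\eps_{j,n} \mid n < p_j\}$ and define $S^p : K \to K$ by $S^p \eps_{j,n} = \eps_{j,n+p_j}$. Call an injective linear map $\al : K \to K$ \emph{admissible} if there is a vector $\rho(\al) \in \Z^r$ with $\al(\eps_{j,n}) = \eps_{j,n+\rho(\al)_j}$ for all $j$ and all large $n$. Then $\al(K)$ has codimension $\sum_j \rho(\al)_j$. Let $\widetilde A$ be the group of affine bijections of $K$ with admissible linear part. Then $A$ is the finite index subgroup of $\widetilde A$ given by $\rho \in 4\Z^r$. We prove that $\widetilde A$ is of type $\rF_{r-1}$. Arrows denote linear parts of affine maps and directions of affine subspaces.

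Let $X$ be the set of pairs $x = (\al,C)$, where $\al$ is admissible and $C \subset K$ is an affine subspace with $K = \al(K) \oplus \vec C$. The \emph{height} of $x$ is $\dim C$. The monoid $\N^r$ acts on $X$ by
$$(\al,C) \cdot p = (\al S^p,\, C + \al(K_p)) \; ,$$
which raises the height by $\sum_j p_j$. We order $X$ by declaring that $x \leq x \cdot p$ for all $p \in \N^r$, and we identify posets with their order complexes. If $q \in \N^r$ has large enough coordinates and $p = q - \rho(\al)$, then $\al S^p = S^q$ and $C + \al(K_p) \subset K_q$. Comparing dimensions, $(\al,C) \cdot p = (S^q,K_q)$. So $X$ is directed, hence contractible.

The group $\widetilde A$ acts on the poset $X$ by $g (\al,C) = (\vec g \al, gC)$. The stabilizer of $(\al,C)$ acts faithfully on the finite set $C$, so it is finite. If $(\al,C)$ and $(\al',C')$ have the same height, then $\al' \al^{-1}$ and any isomorphism $\vec C \to \vec C'$ combine to an admissible bijection. It follows that $\widetilde A$ is transitive on the elements of a given height. Thus $\widetilde A$ acts cocompactly on the subposet $X_{\leq h}$ of elements of height at most $h$.

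Fix $x = (\al,C)$ of height $h > 4r-4$. We claim that $X_{<x} = \{y \mid y < x\}$ is $(r-2)$-connected. For $y < x$ there is a unique $p \neq 0$ with $y \cdot p = x$. Let $J$ be the support of $p$ and $1_J$ its indicator vector. Call $y$ \emph{elementary} if $p = 1_J$. The map $y \mapsto y \cdot (p - 1_J)$ is order preserving, dominates the identity, and retracts $X_{<x}$ onto its elementary elements. So it is a homotopy equivalence.

An elementary $y = (\beta,C')$ is determined by $J$, the vectors $c_j = \beta(\eps_{j,0}) \in \vec C$, $j \in J$, and the affine subspace $C' \subset C$. The only constraint is that the $c_j$ form a basis of a complement of $\vec C'$ in $\vec C$. Equivalently, $y$ is given by a family $(c_j,\lambda_j)_{j \in J}$, where the $\lambda_j : C \to k$ are affine functions with $\vec\lambda_i(c_j) = \delta_{ij}$, and $C' = \bigcap_j \lambda_j^{-1}(0)$. Going up in the poset corresponds to passing to a subfamily. So the elementary elements form the barycentric subdivision of the following flag complex. Its vertices of color $j$ are the triples $(j,c,\lambda)$ with $\vec\lambda(c) = 1$. Two vertices $(j,c,\lambda)$ and $(j',c',\lambda')$ are adjacent if $j \neq j'$ and $\vec\lambda(c') = \vec\lambda'(c) = 0$.

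Take at most $2r-2$ vertices $(j_i,c_i,\lambda_i)$. Since $h > 4r-4$, there is a vector $c \in \bigcap_i \ker \vec\lambda_i$ outside the span of the $c_i$. Choose $\lambda$ such that $\vec\lambda(c) = 1$ and $\vec\lambda(c_i) = 0$ for all $i$. Then $(j,c,\lambda)$ is a common neighbor for every color $j$ different from the $j_i$. The claim now follows from Lemma \ref{lem.flag}.

By the claim, the pair $(X_{\leq h},X_{\leq h-1})$ is $(r-1)$-connected for all $h > 4r-4$. As $X$ is contractible, $X_{\leq h}$ is $(r-2)$-connected for large $h$. A group acting cocompactly and with finite stabilizers on an $(r-2)$-connected complex is of type $\rF_{r-1}$, see \cite{brown}.
\end{proof}

\begin{lemma}\label{lem.mean}
There is an invariant mean $m$ on $G_0$ with $m(K \setminus \{0\}) = 1$.
\end{lemma}
\begin{proof}
For $p,q \in \N^r$, put $W(p,q) = E_p \oplus E_q \oplus E_p \oplus E_q$. Let $\mu_N$ be the average of the uniform probability measures on the finite sets $W(p,q)$, taken over all integer points
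$$(p,q) \in [N,2N)^r \times [2N,3N)^r \; .$$
For these $(p,q)$, the space $W(p,q)$ is invariant under $b_1,b_2,b_3$. It is also invariant under $a_1$, because $E_p \subset E_q$. For $j \geq 2$, the operator $a_j$ maps it onto $W(p + 1_{\{1\}} - 1_{\{j\}},q)$. A given $\gamma \in \Gamma$ maps it onto $W(p+\si(\gamma),q+\si(\gamma))$ as soon as $N$ is large. Finally, $K$ acts trivially on itself by conjugation. Since the above boxes form a F{\o}lner sequence in $\Z^{2r}$, we get that $\|g \cdot \mu_N - \mu_N\|_1 \to 0$ for all $g \in G_0$. Also $\mu_N(\{0\}) \to 0$. Any weak$^*$ limit point of the $\mu_N$ has the required properties.
\end{proof}

The next proof is a variant of the well known argument for the relative property (T) of $\Z^2 \rtimes \operatorname{SL}(2,\Z)$ and its analogues over polynomial rings, see \cite{shalom}.

\begin{lemma}\label{lem.location}
Let $m$ be an invariant mean on $G_0$. Then $m(K) = 1$. If moreover $m(K \cap \ker\chi) = 1$, then $m(\{e\}) = 1$.
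\end{lemma}
\begin{proof}
We use the following observation. Suppose that a mean is invariant under $b_1,b_2,b_3$, and that $Z_<, Z_=, Z_>$ are disjoint sets for which, up to null sets,
\begin{equation}\label{eq.pingpong}
b_1(Z_> \cup Z_=) \subset Z_< \; , \qquad b_2(Z_< \cup Z_=) \subset Z_> \; , \qquad b_3(Z_>) \subset Z_= \; .
\end{equation}
Then all three sets are null. Indeed, the first two inclusions show that $Z_=$ is null and that $Z_<$ and $Z_>$ have the same measure. The third shows that $Z_>$ is null.

Let $\mathcal{M}$ be the space of linear maps $K \to K$ that vanish on all but finitely many basis vectors. We claim that every mean on $\mathcal{M}$ that is invariant under conjugation by the $b_i$ is concentrated on $\{0\}$. Write $M \in \mathcal{M}$ as $M(d_1,d_2) = M_1 d_1 + M_2 d_2$. Let $\deg M_i$ be the largest level of a basis vector not killed by $M_i$, with $\deg 0 = -\infty$. Then $\deg(M_i T) = \deg M_i + 1$. Composing $M$ on the left with an invertible operator does not change the degrees. Composing on the right with $b_1^{-1}$, $b_2^{-1}$, $b_3^{-1}$ turns $(M_1,M_2)$ into, respectively,
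$$(M_1,\, M_2 + M_1 T) \; , \qquad (M_1 + M_2 T,\, M_2) \; , \qquad (M_1,\, M_2 + M_1) \; .$$
Partition $\mathcal{M} \setminus \{0\}$ into $Z_<, Z_=, Z_>$ according to whether $\deg M_1$ is smaller than, equal to, or larger than $\deg M_2$. Then \eqref{eq.pingpong} holds, which proves the claim.

The free group $F$ is not inner amenable \cite{effros}. So the image of $m$ in $F$ is concentrated on $\{e\}$, i.e.\ $m(A) = 1$. Let $m'$ be the image of $m$ under $A \to \Gamma$. Since $T$ commutes with the $b_i$, the map $\Gamma \to \mathcal{M} : \gamma \mapsto \gamma T - T\gamma$ is equivariant for conjugation by the $b_i$. By the claim, $m'$ is concentrated on those $\gamma$ that commute with $T$. Such a $\gamma$ preserves $\ker T^n$, which is the span of the basis vectors of level less than $n$. So $\si(\gamma)_j \leq 0$ for all $j$. As these numbers have sum zero, $\si(\gamma) = 0$, i.e.\ $\gamma - 1 \in \mathcal{M}$. Applying the claim to the equivariant map $\gamma \mapsto \gamma - 1$, we find that $m'(\{1\}) = 1$. Thus $m(K) = 1$.

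Assume now that $m(K \cap \ker\chi) = 1$. Since $\Gamma$ contains all transpositions of basis vectors, each fixed coordinate of $x \in K$ vanishes for $m$-almost every $x$. For $d \in E^2$, let $\nu(d)$ be the smallest level occurring in $d$, with $\nu(0) = \infty$. There are only finitely many coordinates of level $0$. So $m$-almost every $(d_1,d_2)$ satisfies $\nu(d_i) \geq 1$, and hence $\nu(T d_i) = \nu(d_i) - 1$, for $i=1,2$. Partition $K \setminus \{0\}$ into $Z_<, Z_=, Z_>$ by comparing $\nu(d_1)$ with $\nu(d_2)$. Then \eqref{eq.pingpong} holds up to null sets, so that $m(K \setminus \{0\}) = 0$.
\end{proof}

Although an invariant mean on $K \setminus \{0\}$ cannot be concentrated on $\ker\chi$, the automorphism of $\rL\Lambda$ given by $\chi$ is implemented by a unitary in $\rL G_0$. This is the key point of the construction. It uses that the finitely generated group $\Lambda$ has an infinite elementary abelian center, as in the examples of Hall \cite{hall}.

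\begin{lemma}\label{lem.unitary}
There is a unitary $V \in \rL G_0$ such that $V u_l V^* = (-1)^{\chi(l)} u_l$ for all $l \in \Lambda$.
\end{lemma}
\begin{proof}
For $i \geq 1$, put $z_i = e^2_{1,i} \in K$. These linearly independent vectors are fixed by all $a_j$, so they are central in $\Lambda$. Also $\chi(z_i) = 0$. Define $w_i \in \Gamma$ by $w_i(x) = x + \chi(x) z_i$. The operator $w_i$ commutes with all $a_j$. So in $G_0$ we have
$$w_i \, l \, w_i^{-1} = l \, z_i^{\chi(l)} \quad\text{for all } l \in \Lambda \; .$$
In particular, $w_i$ commutes with every $z_j$. The projections
$$f_i := \frac{1 - u_{z_i}}{2} \; \prod_{j < i} \frac{1 + u_{z_j}}{2}$$
are mutually orthogonal and $\tau(f_i) = 2^{-i}$, so that $\sum_i f_i = 1$. They commute with $\rL\Lambda$ and with all $u_{w_j}$. Hence $V := \sum_i f_i u_{w_i}$ is a unitary. Since $f_i u_{z_i} = -f_i$, we get
$$V u_l V^* = \sum_i f_i \, u_l \, u_{z_i}^{\chi(l)} = (-1)^{\chi(l)} u_l \; . \qedhere$$
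\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Since $G_1$ is finitely presented and $\Lambda$ is finitely generated, $G$ and $H$ are finitely presented. In $G$, both $z$ and $t$ commute with $K$. So $G$ is inner amenable by Lemma \ref{lem.mean}. Below we use Britton's lemma and the normal form theorem for HNN extensions, see \cite[Section IV.2]{LS}.

\smallskip\noindent\emph{The group $H$ is not inner amenable.} The argument that a mean concentrates on the edge groups is a special case of results in \cite{DTW}. Let $m$ be an invariant mean on $H$. Every $h \in H \setminus G_1$ has a reduced expression $g_0 t^{\eps_1} g_1 \cdots t^{\eps_n} g_n$ with $n \geq 1$. Assign to $h$ the coset $g_0 \theta(\Lambda)$ if $\eps_1 = 1$, and the coset $g_0 \Lambda$ if $\eps_1 = -1$. This is a well defined map
$$H \setminus G_1 \to G_1/\theta(\Lambda) \;\sqcup\; G_1/\Lambda \; ,$$
which intertwines conjugation by $G_1$ with left translation. The homomorphism $G_1 \to \langle b_1,b_2,b_3 \rangle$ that kills $A$, $z$ and all $a_j$ is trivial on $\Lambda$ and on $\theta(\Lambda)$. So the nonamenable group $\langle b_1,b_2,b_3 \rangle$ acts freely on both coset spaces. It follows that $m(H \setminus G_1) = 0$. By invariance, $m$ gives measure $1$ to
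$$G_1 \cap t^{-1} G_1 t \cap t G_1 t^{-1} = \Lambda \cap \theta(\Lambda) = \ker\chi \subset G_0 \; .$$
Lemma \ref{lem.location} now gives $m(\{e\}) = 1$. So $H$ is not inner amenable. A finite conjugacy class carries an invariant mean, so $H$ is icc.

\smallskip\noindent\emph{The von Neumann algebras are isomorphic.} With $V$ as in Lemma \ref{lem.unitary}, define the unitary
$$U := \frac{1+u_z}{2} + \frac{1-u_z}{2} \, V \in \rL G_1 \; .$$
Then $U u_l U^* = u_{\theta(l)}$ for all $l \in \Lambda$. So there is a homomorphism $\pi$ from $H$ to the unitary group of $\rL G$ with $\pi(g) = u_g$ for $g \in G_1$ and $\pi(t) = U u_t$. We claim that $\tau(\pi(h)) = 0$ for all $h \neq e$. This is clear if $h \in G_1$.

By Britton's lemma in $G$ and Kaplansky's density theorem, we have
\begin{equation}\label{eq.britton}
\tau(x_0 \, u_t^{\eps_1} \, x_1 \cdots u_t^{\eps_n} \, x_n) = 0
\end{equation}
whenever $n \geq 1$, $\eps_i = \pm 1$, $x_i \in \rL G_1$, and $\rE_{\rL\Lambda}(x_i) = 0$ for those $1 \leq i < n$ with $\eps_i \neq \eps_{i+1}$. Let $h = g_0 t^{\eps_1} g_1 \cdots t^{\eps_n} g_n$ be a reduced expression in $H$ with $n \geq 1$. Absorbing the factors $U$ and $U^*$ into the coefficients, we write $\pi(h)$ as a word of the form appearing in \eqref{eq.britton}. If $(\eps_i,\eps_{i+1}) = (1,-1)$, then $g_i \notin \Lambda$ and $x_i = u_{g_i}$. If $(\eps_i,\eps_{i+1}) = (-1,1)$, then $g_i \notin \theta(\Lambda)$ and $x_i = U^* u_{g_i} U$, which is orthogonal to $U^* \rL(\theta(\Lambda)) U = \rL\Lambda$. In both cases $\rE_{\rL\Lambda}(x_i) = 0$. So the claim follows from \eqref{eq.britton}.

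Therefore $\pi$ extends to a trace preserving embedding $\rL H \to \rL G$. Its image contains $\rL G_1$, hence $U$, hence $u_t$. So $\rL H \cong \rL G$. Since $H$ is icc, this algebra is a factor, and $G$ is icc. Since $H$ is not inner amenable, this factor does not have property Gamma \cite{effros}.

\smallskip\noindent\emph{The Cayley graphs are isomorphic.} Choose a set $R_0 \ni e$ of representatives for $G_0/\Lambda$. Then $R = R_0 \cup R_0 z$ is a set of representatives for both $G_1/\Lambda$ and $G_1/\theta(\Lambda)$. So $G$ and $H$ have the same normal forms, namely the words $\omega g$, where $g \in G_1$ and $\omega = \rho_1 t^{\eps_1} \cdots \rho_n t^{\eps_n}$ with $n \geq 0$, $\rho_i \in R$ and no subword $t^{\eps} e t^{-\eps}$. This gives a bijection $\Psi : G \to H$ with $\Psi(xg) = \Psi(x) g$ for all $x \in G$, $g \in G_1$.

Write $x = \omega \rho l$ with $\rho \in R$ and $l \in \Lambda$. Then $xt = \omega \rho t l$ in $G$, and $\Psi(x) z^{\chi(l)} t = \omega \rho t l$ in $H$. The word $\omega \rho t l$ is a normal form, or becomes one after cancelling $t^{-1} t$. So $\Psi(xt) = \Psi(x) z^{\chi(l)} t$. Replacing $x$ by $xz$ does not change $l$. Hence $\Psi$ maps $\{xt,xzt\}$ onto $\{\Psi(x)t,\Psi(x)zt\}$. So if $S$ is a finite generating set of $G_1$, then $\Psi$ is an isomorphism between the Cayley graphs with respect to $S \cup \{t,zt\}$.
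\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.Fn}]
By Lemmas \ref{lem.finiteness} and \ref{lem.mean}, $G_0$ is of type $\rF_{r-1}$ and inner amenable. By Lemma \ref{lem.location}, every finite conjugacy class is contained in $K$. As $\Gamma$ contains all finitary permutations of the basis, it has no finite orbit on $K \setminus \{0\}$. So $G_0$ is icc.

Suppose that the unitaries $x_n \in \rL G_0$ witness property Gamma. The probability measures $\mu_n(g) = |\tau(x_n u_g^*)|^2$ are asymptotically conjugation invariant and vanish at $e$. So all their weak$^*$ limit points are invariant means that vanish on $\{e\}$. By Lemma \ref{lem.location}, $\mu_n(K) \to 1$. Putting $y_n = \rE_{\rL K}(x_n)$, this means that $\|x_n - y_n\|_2 \to 0$. With $V$ as in Lemma \ref{lem.unitary}, we get
$$4 \mu_n(K \setminus \ker\chi) = \|V y_n V^* - y_n\|_2^2 \to 0 \; .$$
So the limit points are concentrated on $K \cap \ker\chi$, contradicting Lemma \ref{lem.location}.
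\end{proof}

\section{Proof of Theorem \ref{thm.torsion}}

Let $Q$ be a countably infinite icc group. We let $Q$ act on $Q^d$ by simultaneous conjugation, and we write $\|x\|_4^4 = \tau((x^*x)^2)$ for $x \in \rL Q$.

\begin{lemma}\label{lem.gap}
If $\rL Q$ does not have property Gamma, there exist a finite set $S \subset Q$ and $\eps > 0$ such that every $x \in \rL Q$ with $\tau(x) = 0$, $\|x\|_2 = 1$ and $\|x\|_4^4 \leq 12$ satisfies
$$\sum_{s \in S} \|u_s x u_s^* - x\|_2^2 > 3\eps \; .$$
\end{lemma}
\begin{proof}
Otherwise there is a sequence of such elements $x_n$ with $\|u_g x_n u_g^* - x_n\|_2 \to 0$ for all $g \in Q$. Let $(y_n)$ be either the sequence of real parts or the sequence of imaginary parts. Then $\tau(y_n) = 0$ and $\|y_n\|_4 \leq 2$. For $R > 0$, put $f_R(\lambda) = \max(-R,\min(\lambda,R))$. Since $f_R$ is $1$-Lipschitz, we have $\|f_R(a) - f_R(b)\|_2 \leq \|a-b\|_2$ for self-adjoint $a,b$. So $f_R(y_n)$ is a bounded central sequence. In the absence of property Gamma, such a sequence is asymptotically scalar in $\|\cdot\|_2$, by \cite[Corollary 3.8]{connes}. Also $\|y_n - f_R(y_n)\|_2 \leq \|y_n\|_4^2 / R \leq 4/R$. Hence $\limsup_n \|y_n\|_2 \leq 4/R$ for every $R$. This gives $\|x_n\|_2 \to 0$, a contradiction.
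\end{proof}

\begin{lemma}\label{lem.random}
Let $\mu$ be a finitely supported probability measure on $Q^d$ such that every tuple in its support generates an infinite subgroup. Let $S \subset Q$ be finite and put $\eta = \sum_{s \in S} \|s \cdot \mu - \mu\|_1$. Then there is an $x \in \C Q$ with $\tau(x) = 0$, $\|x\|_2 = 1$, $\|x\|_4^4 \leq 12$ and
$$\sum_{s \in S} \|u_s x u_s^* - x\|_2^2 \leq 3\eta \; .$$
\end{lemma}
\begin{proof}
View $d$-tuples as homomorphisms from the free group of rank $d$ to $Q$. The \emph{equalizer} of two homomorphisms is the subgroup on which they agree. Among the equalizers of pairs in $\supp\mu$, take those of finite index, and let $\Delta$ be their intersection. It has finite index. Let $\nu$ be the image of $\mu$ under restriction to $\Delta$ and put $\Phi = \supp\nu$. Then the kernel of every $\vphi \in \Phi$ has infinite index in $\Delta$, and so has the equalizer of any two distinct $\vphi,\psi \in \Phi$.

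For $g \in Q$ and distinct $\vphi,\psi \in \Phi$, each of the conditions
$$\vphi(w) = g \; , \qquad \vphi(w)^{-1} \psi(w) = g \; , \qquad \vphi(w) \psi(w)^{-1} = g$$
defines either the empty set or a coset of a subgroup of infinite index in $\Delta$. By Neumann's lemma \cite{neumann}, finitely many such cosets cannot cover $\Delta$. So we can inductively choose $w_1,w_2,\ldots \in \Delta$ such that all the elements $\vphi(w_i)$, $\vphi(w_i)^{-1} \psi(w_i)$ and $\vphi(w_i) \psi(w_i)^{-1}$, with $\vphi \neq \psi$, are nontrivial and different from the elements of these forms obtained from $w_1,\ldots,w_{i-1}$. Define
$$\xi_i := \sum_{\vphi \in \Phi} \nu(\vphi)^{1/2} \, u_{\vphi(w_i)} \; .$$
The $\xi_i$ are orthonormal and have trace zero. The elements $\xi_i^* \xi_i - 1$ are mutually orthogonal, have trace zero, and satisfy $\|\xi_i^* \xi_i - 1\|_2 \leq |\Phi|$. The same holds for the elements $\xi_i \xi_i^* - 1$. Moreover, the Fourier coefficients of $\xi_i$ are the square roots of the image of $\mu$ under the $Q$-equivariant map $\vphi \mapsto \vphi(w_i)$. Since $|\sqrt a - \sqrt b|^2 \leq |a-b|$, it follows that
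$$\sum_{s \in S} \|u_s \xi_i u_s^* - \xi_i\|_2^2 \leq \eta \quad\text{for all } i \; .$$

Put $n = |\Phi|^2$ and $x = n^{-1/2} \sum_{i=1}^n \zeta_i \xi_i$, where the $\zeta_i$ are independent and uniformly distributed on the unit circle. We always have $\tau(x) = 0$ and $\|x\|_2 = 1$. The expectation of $\sum_{s \in S} \|u_s x u_s^* - x\|_2^2$ is at most $\eta$. In the expectation of $\|x\|_4^4$, the term $\tau(\xi_i^* \xi_j \xi_{i'}^* \xi_{j'})$ only survives if $(j,j') = (i,i')$ or $(j,j') = (i',i)$. So this expectation equals
$$\Bigl\| \frac1n \sum_{i=1}^n \xi_i^* \xi_i \Bigr\|_2^2 + \Bigl\| \frac1n \sum_{i=1}^n \xi_i \xi_i^* \Bigr\|_2^2 - \frac{1}{n^2} \sum_{i=1}^n \|\xi_i\|_4^4 \;\leq\; 2 \Bigl(1 + \frac{|\Phi|^2}{n}\Bigr) = 4 \; .$$
By Markov's inequality, each of the two required estimates fails with probability at most $1/3$. So both hold for some choice of the $\zeta_i$.
\end{proof}

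\begin{proof}[Proof of Theorem \ref{thm.torsion}]
Property Gamma implies inner amenability by \cite{effros}. Assume that $Q$ is inner amenable and that $\rL Q$ does not have property Gamma. We construct an infinite locally finite subgroup of $Q$. Take $S$ and $\eps$ as in Lemma \ref{lem.gap}.

Since $Q$ is icc, an invariant mean on $Q \setminus \{e\}$ vanishes on finite sets. By Day's convexity argument, we can therefore inductively choose probability measures $\mu_1,\mu_2,\ldots$ on $Q$, with finite and mutually disjoint supports, such that $\sum_{s \in S} \|s \cdot \mu_i - \mu_i\|_1 \leq 2^{-i}\eps$. For every $d$, the product $\mu = \mu_1 \times \cdots \times \mu_d$ then satisfies $\sum_{s \in S} \|s \cdot \mu - \mu\|_1 \leq \eps$. By Lemmas \ref{lem.gap} and \ref{lem.random}, some tuple in $\supp\mu_1 \times \cdots \times \supp\mu_d$ generates a finite subgroup.

The supports are finite, so K\"{o}nig's lemma provides a single sequence $g_i \in \supp\mu_i$ such that $\langle g_1,\ldots,g_d \rangle$ is finite for every $d$. The $g_i$ are distinct, and hence they generate an infinite locally finite subgroup.
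\end{proof}

\begin{thebibliography}{99}\setlength{\itemsep}{0pt}

\bibitem{BMO} J. Bannon, A. Marrakchi and N. Ozawa, Full factors and co-amenable inclusions. {\it Comm. Math. Phys.} {\bf 378} (2020), 1107--1121.

\bibitem{BZ} E. Bashwinger and M.C.B. Zaremsky, Von Neumann algebras of Thompson-like groups from cloning systems. {\it J. Operator Theory} {\bf 89} (2023), 23--48.

\bibitem{brown} K.S. Brown, Finiteness properties of groups. {\it J. Pure Appl. Algebra} {\bf 44} (1987), 45--75.

\bibitem{connes} A. Connes, Almost periodic states and factors of type III$_1$. {\it J. Funct. Anal.} {\bf 16} (1974), 415--445.

\bibitem{DTW} B. Duchesne, R. Tucker-Drob and P. Wesolek, CAT(0) cube complexes and inner amenability. {\it Groups Geom. Dyn.} {\bf 15} (2021), 371--411.

\bibitem{effros} E.G. Effros, Property $\Gamma$ and inner amenability. {\it Proc. Amer. Math. Soc.} {\bf 47} (1975), 483--486.

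\bibitem{hall} P. Hall, Finiteness conditions for soluble groups. {\it Proc. London Math. Soc. (3)} {\bf 4} (1954), 419--436.

\bibitem{HKE} B. Hayes and S. Kunnawalkam Elayavalli, Strongly 1-bounded inner amenable groups. Preprint, 2026. arXiv:2603.14359.

\bibitem{HK} G. Hjorth and A.S. Kechris, Rigidity theorems for actions of product groups and countable Borel equivalence relations. {\it Mem. Amer. Math. Soc.} {\bf 177} (2005), no.~833.

\bibitem{li} H. Li, A finitely generated inner amenable group whose von Neumann algebra does not have property Gamma. Preprint, 2026. arXiv:2612.12414.

\bibitem{LS} R.C. Lyndon and P.E. Schupp, {\it Combinatorial group theory.} Springer, Berlin, 1977.

\bibitem{MvN43} F.J. Murray and J. von Neumann, On rings of operators IV. {\it Ann. of Math.} {\bf 44} (1943), 716--808.

\bibitem{neumann} B.H. Neumann, Groups covered by permutable subsets. {\it J. London Math. Soc.} {\bf 29} (1954), 236--248.

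\bibitem{shalom} Y. Shalom, Bounded generation and Kazhdan's property (T). {\it Publ. Math. Inst. Hautes \'{E}tudes Sci.} {\bf 90} (1999), 145--168.

\bibitem{vaes} S. Vaes, An inner amenable group whose von Neumann algebra does not have property Gamma. {\it Acta Math.} {\bf 208} (2012), 389--394.

\end{thebibliography}

\end{document}
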